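\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\bar\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{H\"older continuity and injectivity of optimal maps for $C^1$ costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that optimal maps between densities bounded above and below are injective and H\"older continuous for every twisted $C^1$ cost that satisfies Loeper's maximum principle. Neither second derivatives of the cost nor nondegeneracy are assumed, and an example shows that nondegeneracy does not follow from our hypotheses. The exponent depends only on the dimension and the density bounds. The estimate is interior when the target is $c$-convex with respect to the source, and global when the two supports are $c$-convex with respect to each other. The supports must be compactly contained in the domains on which the hypotheses on the cost hold.
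\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main result}
Let $\Omega$ and $\Ob$ be open subsets of two $n$-dimensional Riemannian manifolds, carrying probability measures $\mu=\rho\,d\!\Vol$ and $\bar\mu=\bar\rho\,d\!\Vol$. Given a cost $c:\Omega\times\Ob\to\R$, we study the \emph{optimal map} $T$, which minimizes
\[
\int_\Omega c(x,T(x))\,d\mu(x)\qquad\text{subject to}\qquad T_\#\mu=\bar\mu .
\]
Guillen and Kitagawa \cite{GK} proved that $T$ is injective and continuous in the interior of the support of $\mu$ for $C^3$ costs with invertible mixed Hessian that satisfy a quantitative quasiconvexity condition, (QQConv). They observed that this condition makes sense for every twisted $C^1$ cost, although their proof needs three derivatives. We show that one derivative is enough, and that (QQConv) can be replaced by the weaker maximum principle of Loeper. The hypotheses \eqref{Twist}, \eqref{DomConv} and \eqref{gLp} are recalled in Subsection~\ref{ss:setup}.

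\begin{thm}\label{thm:main}
Let $c\in C^1(\Omega\times\Ob)$ satisfy \eqref{Twist}, \eqref{DomConv} and \eqref{gLp}. Suppose that $\mu$ and $\bar\mu$ have compact supports $X\subset\Omega$ and $Y\subset\Ob$, that $Y$ is $c$-convex with respect to $X$, and that
\[
0<\alpha_1\le\frac{\rho(x)}{\bar\rho(y)}\le\alpha_2<\infty\qquad\text{for a.e. }(x,y)\in X\times Y .
\]
There is $\gamma>0$, depending only on $n$ and $\alpha_2/\alpha_1$, such that the following hold after $T$ is modified on a null set.
\begin{enumerate}
\item For each compact subset $\mathcal R$ of the interior of $X$ there is $C$ with
\begin{equation}\label{eq:biholder}
C^{-1}d(x,x')^{1/\gamma}\le d(T(x),T(x'))\le C\,d(x,x')^{\gamma},\qquad x,x'\in\mathcal R .
\end{equation}
The potential of $T$ is strictly $c$-convex in the interior of $X$.
\item If $X$ is also $c$-convex with respect to $Y$, then $T$ is a homeomorphism of $X$ onto $Y$, and \eqref{eq:biholder} holds with $\mathcal R=X$.
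\end{enumerate}
\end{thm}

The sublevel sets of the potential are convex in the coordinates $p_y(x)=-\nabla_yc(x,y)$. For a $C^1$ cost these coordinates are a priori only homeomorphisms, and it is not even clear that they preserve null sets. Most of our work goes into the following property of the cost, in which $|\cdot|$ denotes Lebesgue measure.

\begin{thm}\label{thm:volume}
Let $n\ge2$, let $c$ be as in Theorem~\ref{thm:main}, and let $X\subset\Omega$ and $Y\subset\Ob$ be any compact sets. For $y\in Y$ the measure $(p_y)_\#\Vol$ is absolutely continuous. There is $N$ such that for all $y\in Y$, all convex bodies $K\subset\conv p_y(X)$ and all Borel sets $E\subset K$,
\begin{equation}\label{eq:volume}
\frac1N\Big(\frac{|E|}{|K|}\Big)^{3/2}\le\frac{\Vol(p_y^{-1}E)}{\Vol(p_y^{-1}K)}\le N\Big(\frac{|E|}{|K|}\Big)^{1/2}.
\end{equation}
If $\diam K$ is below a positive threshold depending on $c$, $X$ and $Y$, then $N$ depends only on $n$.
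\end{thm}

One cannot obtain these theorems by first showing that the cost is nondegenerate.

\begin{prop}\label{prop:example}
For each $n\ge2$ there are an open ball $B\subset\R^n$ centered at $0$ and a cost $c\in C^1(B\times B)$ satisfying \eqref{Twist}, \eqref{DomConv} and \eqref{gLp}, with the following properties. Every smaller concentric ball is $c$-convex with respect to $B$, the mixed Hessian $\nabla_x\nabla_yc(0,0)$ is zero, and \textup{(QQConv)} fails in every neighborhood of $(0,0)$.
\end{prop}

\subsection{Earlier work}
For the quadratic cost, Theorem~\ref{thm:main} is due to Caffarelli \cite{C1,C2}. Jhaveri and Savin \cite{JS} extended his boundary theory to doubling measures. For general costs the theory begins with the fourth order condition of Ma, Trudinger and Wang \cite{MTW} and its weak form (A3w) \cite{TW}. Loeper \cite{L} showed that for smooth costs (A3w) is equivalent to \eqref{gLp} and is necessary for the continuity of optimal maps; see also Kim and McCann \cite{KM}.

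Under (A3w), Figalli, Kim and McCann \cite{FKM} proved interior H\"older continuity and injectivity for nondegenerate $C^4$ costs and strongly $c$-convex targets, with an exponent independent of the cost. V\'etois \cite{Ve} gave another proof of continuity and injectivity, and Chen and Wang \cite{CW} relaxed the hypotheses on the domains. The paper \cite{GK} lowered the regularity of the cost to $C^3$, and its published version also gives H\"older continuity.

For nondegenerate $C^2$ costs, Loeper and Trudinger \cite{LT} developed the convexity theory of potentials. In the same class Jeong \cite{Je} studied the equivalence of \eqref{gLp} and (QQConv), and he gave an example in which it fails without nondegeneracy. Recent global results for smooth costs include those of Hong and Wang \cite{HW} under the strong form of (A3w), and those of Li, Wang and Wang on uniformly $c$-convex domains, described in \cite{JLLS}. The preprint \cite{OAI} proves bi-H\"older estimates for the squared distance on closed manifolds satisfying (A3w). We know of no earlier regularity theorem of this kind for general $C^1$ costs.

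\subsection{Outline of the method}
The first step is a rigidity statement. If $n\ge2$, condition \eqref{gLp} forces the cross difference of $c$ on a product of two small balls to be close to a multiple of a nondegenerate bilinear form. The multiple depends on the two balls. It can tend to $0$ as they shrink, but only more slowly than any power of the radii. The underlying fact, that a map which almost preserves directions is almost a similarity at each scale, is related to Kovalev's theorem on $\delta$-monotone maps \cite{Ko}.

Control on balls is not enough for \eqref{eq:volume}, because sections may be arbitrarily thin. The second step controls the multiple along line segments. At most points of a segment, a level set of a difference of costs is tangent to the segment to better than first order. We show that this difference is then convex in the transversal direction, up to errors that are summable over dyadic scales. The mechanism is reminiscent of the theorem of Debreu and Koopmans \cite{DK} on quasiconvex sums of functions of separate variables.

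The last step compares the masses of a section and of a dual section, in the spirit of \cite{C2,JS}. It uses no Aleksandrov estimate. The result is an engulfing property, from which H\"older continuity follows by an iteration modeled on that of Forzani and Maldonado \cite{FM}.

\subsection{The contributions of this paper}
Compared with the main theorem of \cite{GK}, we lower the regularity of the cost from $C^3$ to $C^1$, remove nondegeneracy, and replace (QQConv) by \eqref{gLp}. The hypotheses on the cost that remain involve only the derivatives needed to define $c$-segments. In addition, $Y$ has to be $c$-convex only with respect to $X$, and we obtain regularity up to the boundary with no smoothness or uniform convexity of the supports.

We do not remove the compact containment of the supports, which is also assumed in \cite{GK}. We make no claim that our exponent is optimal.

\subsection{Organization of paper}
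Section~\ref{s:elements} fixes notation. Section~\ref{s:bilinear} describes the cost at small scales, and Section~\ref{s:midpoint} derives a substitute for (QQConv). Theorem~\ref{thm:volume} is proved in Section~\ref{s:volume}, Theorem~\ref{thm:main} in Section~\ref{s:strict}, and Proposition~\ref{prop:example} in the Appendix.

\section{Elements of $c$-convex geometry}\label{s:elements}

\subsection{Set up and notation}\label{ss:setup}
Put $b=-c$ and
\begin{gather*}
p_y(x)=\nabla_yb(x,y),\qquad q_x(y)=\nabla_xb(x,y),\\
f_{y,y'}(x)=b(x,y')-b(x,y),\qquad g_{x,x'}(y)=b(x',y)-b(x,y).
\end{gather*}
The \emph{cross difference} is
\[
\Delta(x,x';y,y')=f_{y,y'}(x')-f_{y,y'}(x)=g_{x,x'}(y')-g_{x,x'}(y).
\]
We make three assumptions, for all $x,x'\in\Omega$ and $y,y'\in\Ob$.

\smallskip\noindent\textbf{Twist.}
\begin{equation}\label{Twist}\tag{Twist}
p_y\text{ is injective on }\Omega,\text{ and }q_x\text{ is injective on }\Ob .
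\end{equation}
\textbf{$c$-convexity of domains.}
\begin{equation}\label{DomConv}\tag{DomConv}
p_y(\Omega)\text{ and }q_x(\Ob)\text{ are convex.}
\end{equation}
\textbf{Loeper's maximum principle.}
\begin{equation}\label{gLp}\tag{gLp}
f_{y,y'}\circ p_y^{-1}\text{ and }g_{x,x'}\circ q_x^{-1}\text{ have convex sublevel sets.}
\end{equation}

A function with convex sublevel sets is called \emph{quasiconvex}. A set $E\subset\Omega$ is \emph{$c$-convex with respect to} $\bar E\subset\Ob$ if $p_y(E)$ is convex for all $y\in\bar E$, and symmetrically for subsets of $\Ob$. Condition (QQConv) of \cite{GK} asks that the functions $F$ in \eqref{gLp} satisfy
\[
F((1-t)p+tp')-F(p)\le Mt\,(F(p')-F(p))_+,\qquad 0\le t\le 1,
\]
with a fixed $M$. It implies \eqref{gLp}. Our assumptions are symmetric in $x$ and $y$, so every statement about the cost has a \emph{dual} with the variables exchanged. Once $y$ is fixed, we often identify $x$ with $p=p_y(x)$.

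In Sections~\ref{s:bilinear}--\ref{s:volume} we assume $n\ge2$, we let $X\subset\Omega$ and $Y\subset\Ob$ be arbitrary compact sets, and we write
\[
P_y=\conv p_y(X).
\]
By invariance of domain, $(x,y)\mapsto(p_y(x),y)$ is a homeomorphism onto an open set. Hence there is $\delta>0$ such that, for $y\in Y$, the maps $p_y^{-1}$ are defined and equicontinuous on the $\delta$-neighborhoods of the sets $P_y$, with values in a fixed compact subset of $\Omega$. We apply our results to this larger compact set without further comment.

Differences of points and balls in $\Omega$ or $\Ob$ occur only at small scales. They are taken in one of finitely many fixed charts, which also identify the cotangent spaces with $\R^n$. Balls $B_r(\cdot)$ are closed. A constant is \emph{dimensional} if it depends only on $n$, and \emph{uniform} if it depends only on $c$, $X$, $Y$ and parameters already chosen.

\begin{lem}\label{lem:semistrict}
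Let $y\ne y'$ and $F=f_{y,y'}\circ p_y^{-1}$. If $F(p'')<F(p')$, then $F<F(p')$ on the open segment $(p',p'')$. Consequently, if the restriction $\phi$ of $F$ to a line satisfies $\phi(s_0)\le\phi(s_1)$ for some $s_0<s_1$, then $\phi$ is nondecreasing to the right of $s_1$.
\end{lem}

\begin{proof}
We have $F\le F(p')$ on the convex hull of $p'$ and a neighborhood of $p''$. A point of $(p',p'')$ where equality holds would therefore be a local maximum of $F$. This is impossible, since $\nabla f_{y,y'}\ne0$ by \eqref{Twist}.

If $s_2>s_1$ and $\phi(s_2)<\phi(s_1)$, quasiconvexity gives $\phi(s_0)=\phi(s_1)>\phi(s_2)$, contradicting the first assertion. So $\phi(s_2)\ge\phi(s_1)$, and the same argument applies with $(s_1,s_2)$ in place of $(s_0,s_1)$.
\end{proof}

\subsection{$c$-convex functions}\label{ss:potentials}
Let $\mu,\bar\mu,X,Y$ be as in Theorem~\ref{thm:main}. Kantorovich duality \cite[Theorem 5.10]{Vi} provides functions
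\[
u(x)=\max_{y\in Y}\,(b(x,y)-\bar u(y)),\qquad \bar u(y)=\max_{x\in X}\,(b(x,y)-u(x))
\]
such that every optimal plan is supported in
\[
\Gamma=\{(x,y)\in X\times Y: D(x,y)=0\},\qquad D(x,y)=u(x)+\bar u(y)-b(x,y).
\]
The first formula defines the \emph{potential} $u$ on all of $\Omega$. The function $D$ is nonnegative and locally Lipschitz on $\Omega\times Y$. The set $\Gamma$ is compact and projects onto both $X$ and $Y$. If $(x,y)\in\Gamma$ and $u$ is differentiable at $x$, then $\nabla u(x)=q_x(y)$. By \eqref{Twist}, the optimal plan is therefore induced by a map $T$, unique up to null sets, with $(x,T(x))\in\Gamma$ for $\mu$-a.e.\ $x$. We call $u$ \emph{strictly $c$-convex} at $x_0\in X$ if $D(x,y_0)>0$ whenever $(x_0,y_0)\in\Gamma$ and $x\in\Omega\setminus\{x_0\}$.

We shall use repeatedly that
\begin{equation}\label{eq:Df}
\begin{aligned}
D(\cdot,y)-D(\cdot,y')&=f_{y,y'}+\text{const},\\
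D(x,\cdot)-D(x',\cdot)&=g_{x,x'}+\text{const}.
\end{aligned}
\end{equation}
Moreover, $D(\cdot,y)$ is a supremum of functions $f_{y,y'}+\text{const}$ with $y'\in Y$, and $D(x,\cdot)$ is a supremum of functions $g_{x,x'}+\text{const}$ with $x'\in X$.

\section{The cross difference at small scales}\label{s:bilinear}

The following theorem replaces the nondegeneracy of the mixed Hessian.

\begin{thm}\label{thm:bilinear}
There is a uniform $C_*$ such that for each small $\eps>0$ there is $r_0>0$ with the following property. For each $(x_0,y_0)\in X\times Y$ there is a matrix $A$ with $\|A^{\pm1}\|\le C_*$, and for all balls $B\subset B_{r_0}(x_0)$ and $\bar B\subset B_{r_0}(y_0)$, of radii $r$ and $t$, there is $\Lambda=\Lambda(B,\bar B)>0$ such that
\begin{equation}\label{eq:bilinear}
|\Delta(x,x';y,y')-\Lambda\ip{A(x'-x)}{y'-y}|\le\eps\Lambda rt
\end{equation}
for $x,x'\in B$ and $y,y'\in\bar B$. If $\hat y$ is the center of $\bar B$, then for some $x\in B$,
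\begin{equation}\label{eq:size}
\frac\Lambda2\le\frac{|q_x(\hat y+te_1)-q_x(\hat y)|}{t\,|A^Te_1|}\le2\Lambda .
\end{equation}
\end{thm}

We start with a lemma in Euclidean geometry.

\begin{lem}\label{lem:web}
Let $\Phi:B_{3r}(z_0)\to\R^n$ be continuous and injective, and let $\eps$ be below a dimensional constant. Suppose that whenever $z'-z$ is a nonzero multiple of a vector $v=e_i$ or $v=e_i-e_j$, the vector $\Phi(z')-\Phi(z)$ makes an angle at most $\eps$ with the line $\R v$. Then there is $\lambda\ne0$ such that
\[
|\Phi(z')-\Phi(z)-\lambda(z'-z)|\le C\sqrt\eps\,|\lambda|r,\qquad z,z'\in B_r(z_0),
\]
with $C$ dimensional.
\end{lem}

\begin{proof}
Put $t=\sqrt\eps\,r$. For an edge $[z,z+tv]$, define its multiplier $m\ne0$ by $\ip{\Phi(z+tv)-\Phi(z)}{v}=mt|v|^2$. Then $\Phi(z+tv)-\Phi(z)=mt(v+O(\eps))$. The multipliers of a triangle with sides $te_i$, $te_j$, $t(e_i-e_j)$ satisfy
\[
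m_1(e_i+O(\eps))-m_2(e_j+O(\eps))=m_3(e_i-e_j+O(\eps)),
\]
so their ratios are $1+O(\eps)$. A square with sides $te_i,te_j$ is the union of two such triangles, so the same holds for its four sides.

Since $n\ge2$, any two edges of the lattice $z_0+t\mathbb Z^n$ in $B_{2r}(z_0)$ are linked by a chain of $O(r/t)$ squares. Thus all their multipliers equal $\lambda(1+O(\sqrt\eps))$ for one $\lambda\neq0$. Summing along lattice paths proves the estimate for lattice points.

Any other point is reached from a lattice point by $n$ moves $z\mapsto z+se_i$ with $0\le s\le t$. On lines parallel to $e_i$ the component $\Phi_i$ is injective, hence monotone. Suppose that the edges $[z,z+te_j]$ have multipliers at most $m$ in absolute value. Then $|\Phi(z+se_i)-\Phi(z)|\le2mt$. The edge $[z+se_i,z+(s+t)e_i]$ lies in $[z,z+2te_i]$, so its multiplier is at most $3m$ in absolute value. Those of the other edges issuing from $z+se_i$ are then at most $4m$. The $n$ moves therefore change $\Phi$ by at most $C|\lambda|t$.
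\end{proof}

\begin{lem}\label{lem:aligned}
For each $(x_0,y_0)\in\Omega\times\Ob$ and $\eps>0$ there are an invertible matrix $L$ and neighborhoods $U\ni x_0$, $V\ni y_0$ such that, for $x\in U$ and distinct $y,y'\in V$, the angle between $q_x(y')-q_x(y)$ and $L(y'-y)$ is at most $\eps$.
\end{lem}

\begin{proof}
It suffices to treat small $\eps$ and to bound the angle by $C\sqrt\eps$.

\emph{Step 1.} We claim that there is $\sigma>0$ such that, for $(x,y)$ and $(x,y')$ near $(x_0,y_0)$ and $0<|x'-x|\le2\sigma$,
\begin{equation}\label{eq:null}
\Delta(x,x';y,y')=0\ \Longrightarrow\ |\ip{q'-q}{x'-x}|\le\eps|q'-q||x'-x|,
\end{equation}
where $q=q_x(y)$ and $q'=q_x(y')$. Choose $R>0$ such that $q_x^{-1}(B_R(q))$ stays in a fixed compact subset of $\Ob$ for $(x,y)$ near $(x_0,y_0)$. Since $b\in C^1$, for small $\sigma$ the function $G=g_{x,x'}\circ q_x^{-1}$ differs from $\ip{\cdot}{x'-x}$ by at most $\eps R|x'-x|/2$ on $B_R(q)$.

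If \eqref{eq:null} fails, then after exchanging $y$ and $y'$ if necessary we have $G(q)=G(q')$ and $\ip{q'-q}{x'-x}>\eps|q'-q||x'-x|$. The point $q''=q-R(q'-q)/|q'-q|$ then satisfies $G(q'')<G(q')$. As $q\in(q',q'')$, this contradicts the dual of Lemma~\ref{lem:semistrict}.

\emph{Step 2.} Let $a_i=e_i$ for $i\le n$ and $a_{n+1}=n^{-1/2}\sum_i e_i$. Since $p_{y_0}$ is an open map, we can choose $x_i\in B_{\eps\sigma}(x_0+\sigma a_i)$ so that any $n$ of the $n+1$ vectors
\[
\zeta_i=p_{y_0}(x_i)-p_{y_0}(x_0)
\]
are independent. Choose $\delta>0$ with $B_\delta(p_{y_0}(x_i))\subset p_{y_0}(B_{\eps\sigma}(x_i))$ for all $i$. Take a neighborhood $U\subset B_{\eps\sigma}(x_0)$ and a convex neighborhood $V$, so small that Step 1 applies and that $p_y(x')-p_y(x)$ is within $\delta/2$ of $p_{y_0}(x')-p_{y_0}(x_0)$ for $x\in U$, $y\in V$ and $x'\in B_{2\sigma}(x_0)$.

Let $x\in U$, and let $y\ne y'$ in $V$ satisfy $\ip{\zeta_i}{y'-y}=0$. Define $x^\pm\in B_{\eps\sigma}(x_i)$ by $p_{y_0}(x^\pm)=p_{y_0}(x_i)\pm\delta(y'-y)/|y'-y|$. With $y_s=y+s(y'-y)$,
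\[
\Delta(x,x^\pm;y,y')=\int_0^1\ip{p_{y_s}(x^\pm)-p_{y_s}(x)}{y'-y}\,ds
\]
has the sign $\pm$. Hence $\Delta(x,x';y,y')=0$ for some $x'\in B_{\eps\sigma}(x_i)$. Since $x'-x=\sigma(a_i+O(\eps))$, \eqref{eq:null} gives
\begin{equation}\label{eq:planes}
\ip{\zeta_i}{y'-y}=0\ \Longrightarrow\ |\ip{q'-q}{a_i}|\le C\eps|q'-q| .
\end{equation}

\emph{Step 3.} Write $\zeta_{n+1}=\sum_{i\le n}\beta_i\zeta_i$, where all $\beta_i\neq0$, and put $Ly=(\beta_i\ip{\zeta_i}{y})_{i\le n}$. By \eqref{eq:planes}, the map $q_x\circ L^{-1}$ satisfies the hypothesis of Lemma~\ref{lem:web} with $C\eps$ in place of $\eps$. After shrinking $V$, it follows that $q'-q$ makes an angle at most $C\sqrt\eps$ with $\pm L(y'-y)$. The sign is locally constant on the set of triples $(x,y,y')$ with $y\ne y'$. This set is connected if $U$ and $V$ are balls, because $n\ge2$. Replacing $L$ by $-L$ if necessary completes the proof.
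\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
First cover $X\times Y$ by finitely many neighborhoods from Lemma~\ref{lem:aligned} with angle $\pi/16$. Let $L$ be a matrix given by the lemma at a point of $X\times Y$ for a smaller angle. For one of the finitely many matrices $L^0$ of the cover, $L(L^0)^{-1}$ turns every vector by at most $\pi/8$. Such a matrix has bounded condition number, as one sees by testing it on the sum and difference of its extreme singular vectors. After normalizing $L$, we get $\|L^{\pm1}\|\le C_*$ with $C_*$ independent of the angle.

Now use a finite cover for a very small angle, and take $r_0$ much smaller than its Lebesgue number. Put $A=L^T$. Below, $o(1)$ denotes quantities that tend to zero uniformly with the angle. Let $\bar B=B_t(\hat y)$. By Lemma~\ref{lem:web}, for $x$ near $x_0$ and $y,y'\in\bar B$,
\[
q_x(y')-q_x(y)=\lambda(x)\big(L(y'-y)+o(1)t\big),
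\]
where we may take $\lambda(x)=|q_x(\hat y+te_1)-q_x(\hat y)|/(t|Le_1|)$. Integrate along $[x,x']$, and let $\bar\lambda$ be the mean of $\lambda$ on this segment. We obtain
\begin{equation}\label{eq:integrated}
\Delta(x,x';y,y')=\bar\lambda\big(\ip{A(x'-x)}{y'-y}+o(1)|x'-x|t\big).
\end{equation}
In particular, the map $z=t^{-1}(f_{\hat y,\hat y+te_i})_{i\le n}$ satisfies
\[
z(x')-z(x)=\bar\lambda\big(A(x'-x)+o(1)|x'-x|\big).
\]
Lemma~\ref{lem:web}, applied to $z\circ A^{-1}$, yields $\Lambda>0$ with $z(x')-z(x)=\Lambda(A(x'-x)+o(1)r)$ on $B$. Comparing the two formulas gives $|\bar\lambda-\Lambda||x'-x|=o(1)\Lambda r$ for $x,x'\in B$. Together with \eqref{eq:integrated}, this proves \eqref{eq:bilinear}. Taking $[x,x']$ to be a diameter of $B$ proves \eqref{eq:size}.
\end{proof}

The factors $\Lambda$ vary slowly. Let $B'\subset B$ and $\bar B'\subset\bar B$ have radii $r'$ and $t'$. If $r'\ge r/2$ and $t'\ge t/2$, test \eqref{eq:bilinear} on diameters of the smaller balls with $A(x'-x)$ parallel to $y'-y$. This gives $\Lambda(B',\bar B')/\Lambda(B,\bar B)=1+O(C_*\eps)$. In general we iterate along a chain of nested balls. Given $\eta>0$, we get for small enough $\eps$
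\begin{equation}\label{eq:power}
\frac12\Big(\frac{r't'}{rt}\Big)^{\eta}\le\frac{\Lambda(B',\bar B')}{\Lambda(B,\bar B)}\le2\Big(\frac{rt}{r't'}\Big)^{\eta}.
\end{equation}

\begin{cor}\label{cor:holder}
For each $\eta\in(0,1)$ there is a uniform $C$ such that, for $x,x'\in X$, $y\in Y$ and small $t$,
\[
\max_{B_t(y)}|q_x-q_x(y)|\le Ct^{1-\eta},\qquad \osc_{B_t(y)}g_{x,x'}\ge C^{-1}t^{1+\eta}d(x,x').
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:bilinear} at $(x,y)$. By \eqref{eq:size}, \eqref{Twist} and compactness, $\Lambda(B,B_{r_0}(y))$ is uniformly bounded above and below. So \eqref{eq:power} gives $C^{-1}t^\eta\le\Lambda(B,B_t(y))\le Ct^{-\eta}$ for every $B$. Dividing \eqref{eq:bilinear} by $r$ and shrinking $B$ to $x$ gives the first estimate. If $|x'-x|\le r_0$, the second follows from \eqref{eq:bilinear} with $B=B_{|x'-x|}(x)$ and $y'-y$ parallel to $A(x'-x)$. Otherwise $\nabla g_{x,x'}$ is uniformly continuous and bounded away from zero, and the estimate is immediate.
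\end{proof}

Finally, we restate the theorem in the coordinates $p_y$.

\begin{cor}\label{cor:p}
Given $\eps\in(0,\frac1{10}]$ and $\eta>0$, there are uniform $\sigma,r_1>0$ with the following properties. Let $y\in Y$, $p_0\in P_y$, $x(p)=p_y^{-1}(p)$ and $\bar B_0=B_\sigma(y)$. Let $B\subset B_{r_1}(p_0)$ and $\bar B\subset\bar B_0$ be balls of radii $r$ and $t$.
\begin{enumerate}
\item There are a matrix $A$, independent of $B$ and with $\|A^{\pm1}\|\le C_*$, and $a=a(B)>0$, such that for $p,p'\in B$,
\[
|A(x(p')-x(p))-a(p'-p)|\le\eps ar .
\]
\item There are numbers $\Lambda_y(B,\bar B)>0$ satisfying \eqref{eq:power}, such that for $p,p'\in B$ and $y',y''\in\bar B$,
\[
|\Delta(x(p),x(p');y',y'')-\Lambda_y\ip{p'-p}{y''-y'}|\le\eps\Lambda_yrt .
\]
\item There is $k>0$, independent of $B$, such that $\Vol(x(B))/|B|$ is within a dimensional factor of $k\Lambda_y(B,\bar B_0)^n$.
\end{enumerate}
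\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:bilinear} at $(x(p_0),y)$ with some $\eps'\ll\eps$, and let $\sigma=r_0$. Let $B'$, of radius $r'$, be the smallest ball that contains $x(B)$ and is centered at the image of the center of $B$. It lies in $B_{r_0}(x(p_0))$ if $r_1$ is small.

Use \eqref{eq:bilinear} on $B'\times B_t(y)$, divide by $t$, and let $t\to0$. Since $p_y$ is injective, $\Lambda(B',B_t(y))$ stays bounded above and below. If $1/a$ is a limit point, then
\[
|a(p_y(x')-p_y(x))-A(x'-x)|\le\eps'r',\qquad x,x'\in B'.
\]
Some point of $x(B)$ lies on $\partial B'$, so $r'\le2C_*ar$. This proves (1). Statement (2) follows with $\Lambda_y(B,\bar B)=a\Lambda(B',\bar B)$, and \eqref{eq:power} is derived for $\Lambda_y$ as before.

By (1), and because $x(\cdot)$ is a homeomorphism, $Ax(B)$ lies between concentric balls of radii $ar/2$ and $2ar$. If $r_1$ is small, then by \eqref{eq:size} and uniform continuity $\Lambda(B',\bar B_0)$ varies with $B$ by at most a factor $8$. The density of $\Vol$ in the chart is also nearly constant. This proves (3).
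\end{proof}

\section{A substitute for quantitative quasiconvexity}\label{s:midpoint}

Condition (QQConv) may fail in our setting, but a weaker inequality always holds.

\begin{DEF}
Let $0<\kappa\le1/2$. A function $F$ on a convex set is \emph{$\kappa$-convex} if for all $p,p'$ in that set
\[
F\Big(\frac{p+p'}2\Big)\le(1-\kappa)\max\{F(p),F(p')\}+\kappa\min\{F(p),F(p')\}.
\]
\end{DEF}

The right side is nondecreasing in $F(p)$ and in $F(p')$. Hence $\kappa$-convexity is preserved by suprema, as well as by adding constants.

\begin{thm}\label{thm:midpoint}
Let $y,y'\in Y$ and $F=f_{y,y'}\circ p_y^{-1}$.
\begin{enumerate}
\item For every $\kappa<1/2$ there is a uniform $r>0$ such that $F$ is $\kappa$-convex on each convex subset of $P_y$ of diameter at most $r$.
\item There is a uniform $\kappa>0$ such that $F$ is $\kappa$-convex on $P_y$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{gLp}, it suffices to consider $p_0,p_1\in P_y$ with $h=F(p_1)-F(p_0)>0$. Let $x_0,x_1,x_m$ correspond to $p_0$, $p_1$ and their midpoint.

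(1) The idea is to move $y'$ until the two endpoints lie on the same level set. Put $\xi=x_1-x_0$. By Corollary~\ref{cor:p}(1), $x_m-x_0=\xi/2+o(|\xi|)$ uniformly as $|p_1-p_0|\to0$. Apply Theorem~\ref{thm:bilinear} at $(x_0,y')$, and for $0\le t\le r_0$ set
\[
y_t=y'-tA\xi/|A\xi|,\qquad G_t(x)=\Delta(x_0,x;y_t,y').
\]
If $\eps$ and then $r$ are small enough, \eqref{eq:bilinear} on $B_{|\xi|}(x_0)\times B_t(y')$ gives
\[
G_t(x_m)\le(1-\kappa)G_t(x_1).
\]
Suppose that $G_t(x_1)=h$ for some $t$. Since $f_{y,y'}=f_{y,y_t}+f_{y_t,y'}$, the function $f_{y,y_t}$ takes equal values at $x_0$ and $x_1$. By \eqref{gLp} its value at $x_m$ is no larger. Therefore
\[
f_{y,y'}(x_m)-f_{y,y'}(x_0)\le G_t(x_m)\le(1-\kappa)h .
\]
If there is no such $t$, then $h>G_{r_0}(x_1)\ge C^{-1}|\xi|$ with $C$ uniform, by \eqref{eq:bilinear} and \eqref{eq:size}. Since $b\in C^1$, in this case
\[
f_{y,y'}(x_m)-f_{y,y'}(x_0)=h/2+o(|\xi|)\le(1-\kappa)h
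\]
for small $r$.

(2) Take $r$ from (1) with $\kappa=1/3$. Divide $[p_0,p_1]$ into a uniform number $j\ge2$ of equal steps of length at most $r/2$, and let $h_1,\dots,h_j$ be the increments of $F$. By (1), $h_i>0$ implies $h_{i+1}\ge h_i/2$. Some $h_i$ is at least $h/j$, so $h_j\ge2^{-j}h/j$. The midpoint lies between $p_0$ and the last division point before $p_1$. By \eqref{gLp}, the value of $F$ there is at most $F(p_1)-2^{-j}h/j$.
\end{proof}

\begin{lem}\label{lem:iterate}
Let $F$ be $\kappa$-convex on a convex set $K$, with $F\le a$ on $K$ and $F(p_0)=a-H$ for some $p_0\in K$. Then for each integer $k\ge0$,
\begin{align}
F&\le a-\kappa^kH&&\text{on }p_0+(1-2^{-k})(K-p_0),\label{eq:far}\\
F&\le F(p_0)+(1-\kappa)^kH&&\text{on }p_0+2^{-k}(K-p_0).\label{eq:near}
\end{align}
\end{lem}

\begin{proof}
Use induction on $k$. In \eqref{eq:far}, each point of the $(k+1)$st set is the midpoint of a point of the $k$th set and a point of $K$. In \eqref{eq:near}, it is the midpoint of a point of the $k$th set and $p_0$.
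\end{proof}

\section{The volume of $c$-convex sets}\label{s:volume}

In this section we prove Theorem~\ref{thm:volume}. Apply Corollary~\ref{cor:p} with $\eps=1/10$ and $\eta=1/(1000n)$. Fix $y\in Y$ and $p_0\in P_y$, and work in the coordinates $p_y$. The letter $C$ denotes dimensional constants. Define
\[
w(p,r)=\Lambda_y(B_r(p),\bar B_0),\qquad W_r(p)=\frac{\Vol(p_y^{-1}B_r(p))}{|B_r(p)|},
\]
so that $W_r$ is within a dimensional factor of $kw(\cdot,r)^n$. All balls used below lie in $B_{r_1}(p_0)$. By \eqref{eq:power},
\begin{equation}\label{eq:w}
C^{-1}\Big(\frac{r'}r\Big)^\eta\le\frac{w(p',r')}{w(p,r)}\le C\Big(\frac r{r'}\Big)^\eta\qquad\text{if }|p'-p|\le r,\ r'\le r .
\end{equation}
Let $r=|p'-p|$, let $y',y''\in B_{\sigma/3}(y)$, and put $t=|y''-y'|/\sigma$. Corollary~\ref{cor:p}(2) on $B_r(p)\times B_{\sigma t}(y')$ gives
\begin{align}
|\Delta(p,p';y',y'')|&\le C\sigma w(p,r)\,r\,t^{1-\eta},\label{eq:upper}\\
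\Delta(p,p';y',y'')&\ge C^{-1}\sigma w(p,r)\,r\,t^{1+\eta}\quad\text{if }\angle(p'-p,y''-y')\le\tfrac\pi4.\label{eq:lower}
\end{align}

Given orthogonal unit vectors $\xi$ and $e$, put
\[
y_\theta=y+\frac\sigma{10}(e+\theta\xi),\qquad F_\theta=f_{y,y_\theta},\qquad|\theta|\le2 .
\]
Each $F_\theta$ is quasiconvex. By \eqref{eq:lower}, $F_\theta$ increases strictly in the direction $e$ when $|\theta|\le1$. In the direction $\xi$, the functions $F_1$, $-F_{-1}$, and $F_{\theta'}-F_\theta$ for $\theta'>\theta$ increase strictly.

The key lemma says that if $F_\theta$ is nearly constant along a long segment in the direction $\xi$, then it is nearly convex in the direction $e$. The error is a negative power of the aspect ratio, and does not involve the modulus of continuity of $\nabla c$.

\begin{lem}\label{lem:transversal}
There is a dimensional $R_0$ with the following property. Let $R\ge R_0$, $B_{10Rd}(p_*)\subset B_{r_1}(p_0)$ and $|\theta|\le1$, and put $h=\sigma d\,w(p_*,d)$. Suppose that
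\[
|F_\theta(p_*+s\xi)-F_\theta(p_*)|\le h\qquad\text{for }|s|\le Rd .
\]
Then $\phi(t)=F_\theta(p_*+te)-F_\theta(p_*)$ satisfies
\[
\phi(\pm d)\le\tfrac12\phi(\pm2d)+3R^{-1/5}h .
\]
\end{lem}

\begin{proof}
Denote the point $p_*+d(s\xi+te)$ by $(s,t)$, and put
\[
F=\frac{F_\theta-F_\theta(p_*)}h,\qquad G=\frac{F_{\theta+\vartheta}-F_\theta}h,\qquad\vartheta=R^{-1/4}.
\]
Both $F$ and $F+G$ are quasiconvex. We have $|F(s,0)|\le1$ for $|s|\le R$, and $\varphi(t)=F(0,t)$ is bounded by $C$ for $|t|\le2$.

Let $\beta=1/100$, and let $P,P'$ be points of the disc $s^2+t^2\le R^2$ at distance $\ell$. If $R^{-1}\le\ell$, then by \eqref{eq:w} the ratio $w(P,\ell d)/w(p_*,d)$ lies between $C^{-1}R^{-3\eta}$ and $CR^{3\eta}$. For large $R$, \eqref{eq:w}--\eqref{eq:lower} therefore give
\begin{equation}\label{eq:FG}
\begin{aligned}
|F(P')-F(P)|&\le R^{\beta}(\ell+R^{-1}),\\
|G(P')-G(P)|&\le R^{\beta-1/4}(\ell+R^{-1}),\\
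F(P')-F(P)&\ge R^{-\beta}\ell&&\text{if }P'-P=(0,\ell),\ \ell\ge R^{-1},\\
G(P')-G(P)&\ge R^{-\beta-1/4}\ell&&\text{if }P'-P=(\ell,0),\ \ell\ge R^{-1}.
\end{aligned}
\end{equation}

\emph{Step 1: the variables separate.} Let $L=R^{1/2}$, $|s|,|s'|\le L$ and $|t|\le2$. By \eqref{eq:FG},
\[
F(\pm R/2,-R^{3\beta})\le1-R^{2\beta}\le-4R^\beta\le F(s,t).
\]
For one choice of sign, the segment from $(s,t)$ to $(\pm R/2,-R^{3\beta})$ contains a point $(s',t')$, and $|t'-t|\le CR^{3\beta-1/2}$. Quasiconvexity gives $F(s',t')\le F(s,t)$. Hence $F(s',t)\le F(s,t)+CR^{4\beta-1/2}$, and the same holds with $s$ and $s'$ exchanged. Also $|G(s,t)-G(s,0)|\le3R^{\beta-1/4}$. With $g(s)=G(s,0)$ and $\delta=R^{-1/5}$, we conclude that
\begin{equation}\label{eq:separate}
|(F+G)(s,t)-\varphi(t)-g(s)|\le\delta,\qquad|s|\le L,\ |t|\le2 .
\end{equation}

\emph{Step 2: averaging over the levels.} The function $g$ is strictly increasing; let $\psi$ be its inverse. Put $a_0=g(-L/2)$ and $a_1=g(L/2)$. By \eqref{eq:FG}, for $a\in[a_0,a_1]$ and $|j|\le C$ the number $\psi(a+j)$ is defined, lies in $[-L,L]$, and differs from $\psi(a)$ by $O(R^{\beta+1/4})$. Consequently
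\begin{equation}\label{eq:shift}
\begin{aligned}
\int_{a_0}^{a_1}\big(\psi(a+j)-\psi(a)\big)\,da&=\int_0^j\big(\psi(a_1+j')-\psi(a_0+j')\big)\,dj'\\
&=jL+O(R^{\beta+1/4}).
\end{aligned}
\end{equation}
Let $\tau=\pm1$. By \eqref{eq:separate}, $F+G\le a+\delta$ at the two points $(\psi(a),0)$ and $(\psi(a-\varphi(2\tau)),2\tau)$. The same inequality then holds at their midpoint. Using \eqref{eq:separate} once more, we find
\[
\tfrac12\psi(a)+\tfrac12\psi(a-\varphi(2\tau))\le\psi(a-\varphi(\tau)+2\delta).
\]
Subtract $\psi(a)$, integrate over $[a_0,a_1]$, and apply \eqref{eq:shift}. After division by $L$ this gives
\[
\varphi(\tau)\le\tfrac12\varphi(2\tau)+2\delta+O(R^{\beta-1/4})\le\tfrac12\varphi(2\tau)+3\delta .\qedhere
\]
\end{proof}

At most points of a segment, this lemma can be applied at all small scales with one and the same $\theta$.

\begin{lem}\label{lem:segment}
Let $I$ be a segment with midpoint $p_0$ and length $\ell\le r_1/20$, and let $0<d\le r_1/20$. Then, for both signs,
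\[
\avg_IW_d^{\pm2}\le C\,W_{\max\{\ell,d\}}(p_0)^{\pm2},
\]
where $\avg_I$ denotes the mean with respect to length.
\end{lem}

\begin{proof}
If $d\ge\ell$ this follows from \eqref{eq:w}, so assume $d<\ell$. Let $\xi$ be the direction of $I$, and choose a unit vector $e\perp\xi$. Write $p(s)=p_0+s\xi$ for $|s|\le2\ell$, and identify $I$ with $[-\ell/2,\ell/2]$.

\emph{Step 1: tangent level sets.} Let $\theta(s)$ be the least $\theta\in[-1,1]$ such that $F_\theta(p(\cdot))$ is nondecreasing on $[s,2\ell]$. It exists, since $\theta=1$ has this property and the property is closed. Clearly $\theta(s)$ is nonincreasing in $s$. If $-1\le\theta<\theta(s)$, then $F_\theta(p(\cdot))$ is decreasing on $[-2\ell,s]$ by Lemma~\ref{lem:semistrict}. This is also true for $\theta=-1$ in any case. Letting $\theta\uparrow\theta(s)$, we see that $F_{\theta(s)}(p(\cdot))$ attains its minimum at $s$. Using this fact at both $s$ and $s'$, and then \eqref{eq:upper}, we get
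\begin{equation}\label{eq:tangent}
\begin{aligned}
0&\le F_{\theta(s)}(p(s'))-F_{\theta(s)}(p(s))\le\Delta(p(s),p(s');y_{\theta(s')},y_{\theta(s)})\\
&\le C\sigma w(p(s),|s'-s|)\,|s'-s|\,|\theta(s')-\theta(s)|^{1/2}.
\end{aligned}
\end{equation}
Extend $\theta$ by constants outside $[-2\ell,2\ell]$, and put
\[
m(s)=1+\ell\,\sup_{r>0}\frac{|d\theta|([s-r,s+r])}r .
\]
Then $|\theta(s')-\theta(s)|\le m(s)|s'-s|/\ell$. The measure $|d\theta|$ has mass at most $2$. The weak type inequality for the maximal function therefore gives $|\{s\in I:m(s)>\lambda\}|\le C\ell/\lambda$, and so
\begin{equation}\label{eq:maximal}
\avg_Im^{1/2}\le C .
\end{equation}

\emph{Step 2: iteration.} Fix $s\in I$ with $m=m(s)<\infty$, and put $p_*=p(s)$ and $\theta=\theta(s)$. For $j\ge0$ define
\[
R_j=2^{j/4}R_0,\qquad d_j=\frac{\ell}{mR_j^4},\qquad w_j=w(p_*,d_j),
\]
where $R_0$ is a large dimensional constant. Note that $d_{j-1}=2d_j$ and $R_jd_j\le\ell$. If $|s'-s|\le R_jd_j$, then $|\theta(s')-\theta(s)|\le R_j^{-3}$. By \eqref{eq:w}, the right side of \eqref{eq:tangent} is then at most $CR_j^{\eta-1/2}\sigma d_jw_j\le\sigma d_jw_j$. Thus Lemma~\ref{lem:transversal} applies with $R=R_j$ and $d=d_j$.

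By \eqref{eq:w}--\eqref{eq:lower}, both $\phi(d_j)$ and $-\phi(-d_j)$ are within a dimensional factor of $\sigma d_jw_j$. The two inequalities of the lemma therefore give, for $j\ge1$,
\begin{align*}
\frac{\phi(d_j)}{d_j}&\le(1+CR_j^{-1/5})\,\frac{\phi(d_{j-1})}{d_{j-1}},\\
\frac{|\phi(-d_j)|}{d_j}&\ge(1-CR_j^{-1/5})\,\frac{|\phi(-d_{j-1})|}{d_{j-1}} .
\end{align*}
If $R_0$ is large, the products of these factors converge to positive numbers. The first inequality yields $w_j\le Cw_0$, and the second yields $w_j\ge C^{-1}w_0$. Using \eqref{eq:w} for the scales between $d_0$ and $\ell$, we obtain for every $d\le\ell$
\[
C^{-1}m(s)^{-\eta}\le\frac{w(p(s),d)}{w(p_0,\ell)}\le C\,m(s)^{\eta}.
\]
Since $2n\eta\le1/2$, the lemma follows from \eqref{eq:maximal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $r_2=r_1/20$ and $d\le r_2$. By Lemma~\ref{lem:segment},
\begin{equation}\label{eq:A2}
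\avg_IW_d^2\cdot\avg_IW_d^{-2}\le N_1
\end{equation}
for all segments $I\subset P_y$ of length at most $r_2$, with $N_1$ dimensional. A longer segment is a union of pieces with lengths in $[r_2/2,r_2]$. For $r$ in this range, $W_r$ is uniformly bounded above and below, by uniform continuity of $p_y$ and its inverse. So \eqref{eq:A2} holds for all segments in $P_y$, with $N_1$ uniform.

We pass from segments to convex bodies $K$ by the Blaschke--Petkantschin formula
\[
\int_K\int_KH(p,p')\,dp\,dp'=\int\Big(\int_{K\cap\mathsf l}\int_{K\cap\mathsf l}H(s,s')\,|s-s'|^{n-1}ds\,ds'\Big)d\mathsf l ,
\]
in which $H\ge0$ and $d\mathsf l$ is the suitably normalized invariant measure on lines. For $H(p,p')=W_d(p)^2W_d(p')^{-2}$, the inner integral is at most $N_1|K\cap\mathsf l|^{n+1}$. For $H=1$, it equals $\frac2{n(n+1)}|K\cap\mathsf l|^{n+1}$. Hence
\[
\avg_KW_d^2\cdot\avg_KW_d^{-2}\le n^2N_1 .
\]
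By Jensen's inequality, $\avg_KW_d^2\le n^2N_1(\avg_KW_d)^2$, and the right side stays bounded as $d\to0$. Since $X$ is arbitrary, $(p_y)_\#\Vol$ has a density $J\in L^2_{\rm loc}(p_y(\Omega))$. Then $W_d\to J$ almost everywhere, and Fatou's lemma gives
\[
\avg_KJ^2\cdot\avg_KJ^{-2}\le n^2N_1 .
\]
For any Borel set $E\subset K$, H\"older's inequality gives
\[
|E|^{3/2}\Big(\int_KJ^{-2}\Big)^{-1/2}\le\int_EJ\le|E|^{1/2}\Big(\int_KJ^2\Big)^{1/2}.
\]
Applying this to $E$ and to $K$ itself proves \eqref{eq:volume} with $N=n\sqrt{N_1}$.
\end{proof}

\section{Strict $c$-convexity and H\"older continuity}\label{s:strict}

We return to the setting of Theorem~\ref{thm:main}, with $n\ge2$ and with the notation of Subsection~\ref{ss:potentials}. To treat both parts of the theorem at once, fix a compact set $\mathcal R\subset X$ and $\varrho>0$ such that
\begin{equation}\label{eq:regular}
P_y\cap B_\varrho(p_y(x_0))\subset p_y(X)\qquad\text{for all }x_0\in\mathcal R,\ y\in Y .
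\end{equation}
Such a $\varrho$ exists if $\mathcal R$ lies in the interior of $X$. It also exists for $\mathcal R=X$ when $X$ is $c$-convex with respect to $Y$.

\begin{thm}\label{thm:contact}
There are $\gamma=\gamma(n,\alpha_2/\alpha_1)>0$ and $C<\infty$ such that, whenever $(x_0,y_0),(x_1,y_1)\in\Gamma$ and $x_0\in\mathcal R$,
\begin{equation}\label{eq:contact}
d(x_0,x_1)\le C\,d(y_0,y_1)^\gamma,\qquad d(y_0,y_1)\le C\,d(x_0,x_1)^\gamma .
\end{equation}
\end{thm}

Since $X$ and $Y$ have positive volume, Theorem~\ref{thm:volume} and its dual show that the convex sets $P_y$ and $q_x(Y)$, for $y\in Y$ and $x\in X$, have nonempty interior. By compactness they contain balls of a uniform radius. Define the sections
\[
S_h(y)=\{x\in p_y^{-1}(P_y):D(x,y)\le h\},\qquad \bar S_h(x)=\{y\in Y:D(x,y)\le h\}.
\]
For $h>0$ they are convex bodies in the coordinates $p_y$ and $q_x$, respectively. Each contains a point of $X$, respectively $Y$, where $D=0$.

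Let $\kappa$ and $N$ be constants for which $\kappa$-convexity in Theorem~\ref{thm:midpoint}, the estimate \eqref{eq:volume}, and their duals hold on the sections under consideration. The functions $D(\cdot,y)$ and $D(x,\cdot)$ are then $\kappa$-convex there as well. Let $\lambda\in(0,1]$ satisfy $\lambda\diam p_y(S_h(y))\le\varrho$ for these sections. A constant is \emph{structural} if it depends only on $n$, $\kappa$, $N$ and $\lambda$.

The first lemma is a counterpart of the cone comparison in \cite[Section 3]{GK}.

\begin{lem}\label{lem:core}
There is a structural $C_1\ge1$ such that the following hold for $h>0$.
\begin{enumerate}
\item If $S_h(y')$ meets $\mathcal R$, there is a compact set $\bar E\subset Y$ with
\[
\Vol(\bar E)\ge C_1^{-1}\alpha_1\Vol(S_h(y')),\qquad D\le C_1h\ \text{ on }S_h(y')\times\bar E .
\]
\item For every $x'\in X$ there is a compact set $E\subset X$ with
\[
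\Vol(E)\ge C_1^{-1}\alpha_2^{-1}\Vol(\bar S_h(x')),\qquad D\le C_1h\ \text{ on }E\times\bar S_h(x').
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Work in the coordinates $p_{y'}$. Let $K$ be the section and let $p_0\in K$ be a point of $\mathcal R$. By \eqref{eq:regular}, $K'=p_0+\lambda(K-p_0)$ lies in $K\cap X$. By John's theorem, $K'$ lies between an ellipsoid and its concentric dilate by $n$. Let $Z$ be the dilate of $K'$ by $1/2$ about their center. Then
\begin{equation}\label{eq:central}
Z+\frac\lambda{4n}(K-K)\subset K,\qquad|Z|=(\lambda/2)^n|K| .
\end{equation}
Let $\bar E$ be the set of $y$ such that $(p_*,y)\in\Gamma$ for some $p_*\in Z$. Then $\bar\mu(\bar E)\ge\mu(Z)$, so $\Vol(\bar E)\ge\alpha_1\Vol(Z)$. The volume bound now follows from \eqref{eq:volume}.

Take such $p_*$ and $y$. By \eqref{eq:Df}, the function $F=D(\cdot,y')-D(\cdot,y)$ is $\kappa$-convex. We have $F\le h$ on $K$ and $F(p_*)\ge0$. Let $p\in K$, and write $F(p)=h-H$. By \eqref{eq:central}, $p_*\in p+(1-2^{-k})(K-p)$ for a structural $k$. So \eqref{eq:far} gives $0\le h-\kappa^kH$, and therefore
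\[
D(p,y)=D(p,y')-F(p)\le H\le\kappa^{-k}h .
\]

(2) The proof is the same with the variables exchanged. Here we take $K'=K$, because the section is contained in $Y$.
\end{proof}

Combining the two parts of this lemma gives the engulfing property.

\begin{lem}\label{lem:engulf}
There is $C_0\geq 1$, depending only on $n,\kappa,N,\lambda$ and $\alpha_2/\alpha_1$, such that for $x_0\in\mathcal R$, $x,x'\in X$, $y,y'\in Y$ and $h\ge0$,
\begin{equation}\label{eq:engulf}
D(x_0,y'),\,D(x,y'),\,D(x',y'),\,D(x',y)\le h\ \Longrightarrow\ D(x,y)\le C_0h .
\end{equation}
Only the values of $\kappa,N,\lambda$ on $S_{C_1^2h}(y')$ and $\bar S_{C_1h}(x')$ are used.
\end{lem}

\begin{proof}
We may assume $h>0$. Let $\bar E$ be given by Lemma~\ref{lem:core}(1). Since $x'\in S_h(y')$, it is contained in $\bar S:=\bar S_{C_1h}(x')$. Let $E$ be given by Lemma~\ref{lem:core}(2) for the section $\bar S$. Since $y'\in\bar S$, we have $E\subset S_{C_1^2h}(y')$.

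Apply \eqref{eq:near} to $D(\cdot,y')$ at a point where it vanishes. This shows that, in the coordinates $p_{y'}$, the section $S_h(y')$ contains a homothetic copy of $S_{C_1^2h}(y')$ with a structural ratio. Using \eqref{eq:volume}, we obtain with structural constants
\begin{align*}
\Vol(\bar S)&\le C\alpha_2\Vol(S_{C_1^2h}(y'))\le C\alpha_2\Vol(S_h(y'))\le C\frac{\alpha_2}{\alpha_1}\Vol(\bar E).
\end{align*}
Now work in the coordinates $q_{x'}$. By the dual of \eqref{eq:volume}, $|\bar E|\ge\delta|\bar S|$, where $\delta>0$ has the dependence allowed for $C_0$. Choose $k$ with $n2^{-k}<\delta$. Then $\bar E$ meets the dilate of $\bar S$ by $1-2^{-k}$ about the point $y\in\bar S$.

The function $G=D(x',\cdot)-D(x,\cdot)$ is $\kappa$-convex, and $G\le C_1h$ on $\bar S$. Since $x\in S_h(y')$, we also have $G\ge-C_1h$ on $\bar E$. Write $G(y)=C_1h-H$. Then \eqref{eq:far} gives $\kappa^kH\le2C_1h$, and so
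\[
D(x,y)=D(x',y)-G(y)\le H\le2C_1\kappa^{-k}h .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:decay}
If \eqref{eq:engulf} holds for all $h\le h_0$, with some $h_0>0$, then \eqref{eq:contact} holds with an exponent that depends only on $C_0$.
\end{lem}

\begin{proof}
Choose $\kappa'<1/2$ and $\alpha>0$, depending only on $C_0$, such that
\[
\frac{1-\kappa'}{1+\kappa'/C_0}\le2^{-1-\alpha}.
\]
Let $Y_\tau$ be the dilate of $Y$ by $\tau$ about $y_0$, in the coordinates $q_{x_0}$. Let $X_\tau$ be the dilate of $P_{y_0}$ by $\tau$ about $x_0$, in the coordinates $p_{y_0}$. We consider only small $\tau$, so that $Y_\tau\subset Y$ and, by \eqref{eq:regular}, $X_\tau\subset X$. Constants and thresholds below are independent of the points of $\Gamma$ involved. We claim that
\begin{equation}\label{eq:decay}
\max_{Y_\tau}D(x_0,\cdot)+\max_{X_\tau}D(\cdot,y_0)\le C\tau^{1+\alpha}.
\end{equation}

Let $y\in Y_\tau$, and let $y_m$ be the midpoint of $y_0$ and $y$ in the coordinates $q_{x_0}$. Choose $x'$ with $(x',y_m)\in\Gamma$. Then
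\[
D(x_0,y_m)\le C_0D(x',y_0).
\]
Indeed, if $D(x',y_0)\le h_0$, this is \eqref{eq:engulf} with $x=x_0$ and $y'=y_0$. Otherwise it holds because $D(x_0,y_m)\le h_0$ for small $\tau$. By the dual of Theorem~\ref{thm:midpoint}(1), the function $G=D(x_0,\cdot)-D(x',\cdot)$ is $\kappa'$-convex on $Y_\tau$ for small $\tau$. It satisfies
\[
G(y_0)\le-D(x_0,y_m)/C_0,\qquad G(y_m)=D(x_0,y_m),\qquad G(y)\le D(x_0,y).
\]
Hence $D(x_0,y_m)\le2^{-1-\alpha}D(x_0,y)$. Every point of $Y_{\tau/2}$ is such a midpoint, so iteration bounds the first term of \eqref{eq:decay}.

For the second term, let $x_m$ be the midpoint of $x_0$ and $x\in X_\tau$, and choose $y'$ with $(x_m,y')\in\Gamma$. Now \eqref{eq:engulf} with $x'=x_0$ gives $D(x_m,y_0)\le C_0D(x_0,y')$. The same argument, applied to $D(\cdot,y_0)-D(\cdot,y')$, completes the proof of \eqref{eq:decay}.

To prove the first inequality in \eqref{eq:contact}, we may assume that $d(y_0,y_1)$ is small. Take a small $\tau>0$ with $d(y_0,y_1)\le\tau^{1+\alpha}$. Since $D$ is Lipschitz, $D(x_0,y_1)\le C\tau^{1+\alpha}$. By \eqref{eq:decay} and \eqref{eq:engulf}, with $x=x_1$, $x'=x_0$ and $y'=y_1$, we get $D(x_1,\cdot)\le C\tau^{1+\alpha}$ on $Y_\tau$. Hence, by \eqref{eq:Df},
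\[
\osc_{Y_\tau}g_{x_0,x_1}\le C\tau^{1+\alpha}.
\]
The set $q_{x_0}(Y_\tau)$ contains a ball of radius $\tau/C$. By the first estimate in Corollary~\ref{cor:holder}, $Y_\tau$ contains a ball of radius $C^{-1}\tau^{1/(1-\eta)}$. The second estimate then gives
\[
\tau^{(1+\eta)/(1-\eta)}\,d(x_0,x_1)\le C\tau^{1+\alpha}.
\]
For $\eta$ small in terms of $\alpha$, we conclude that $d(x_0,x_1)\le C\tau^{\alpha/2}$. This proves the first inequality with $\gamma=\alpha/(2+2\alpha)$.

Similarly, if $d(x_0,x_1)\le\tau^{1+\alpha}$, then \eqref{eq:engulf} with $x'=x_1$, $y'=y_0$ and $y=y_1$ gives $D(\cdot,y_1)\le C\tau^{1+\alpha}$ on $X_\tau$. So $\osc_{X_\tau}f_{y_0,y_1}\le C\tau^{1+\alpha}$, and the dual of Corollary~\ref{cor:holder} gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
First use the values of $\kappa$ and $N$ that are valid on all of $P_y$ and $q_x(Y)$, together with $\lambda=\min\{1,\varrho/\sup_y\diam P_y\}$. Lemmas~\ref{lem:engulf} and~\ref{lem:decay} give \eqref{eq:contact} with some positive exponent.

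In particular, if $(x_0,y_0)\in\Gamma$ and $x_0\in\mathcal R$, then $\bar S_0(x_0)=\{y_0\}$ and $S_0(y_0)\cap X=\{x_0\}$. Since $S_0(y_0)$ is convex in the coordinates $p_{y_0}$, \eqref{eq:regular} forces $S_0(y_0)=\{x_0\}$. By compactness, the diameters of $S_h(y')$ and $\bar S_h(x')$ therefore tend to zero as $h\to0$, uniformly over all $x_0\in\mathcal R$, $x'\in X$ and $y'\in Y$ with $D(x_0,y'),D(x',y')\le h$.

For small $h$ we may thus apply Lemma~\ref{lem:engulf} again, now with $\kappa=1/3$, $\lambda=1$ and $N$ dimensional. The new constant $C_0$ depends only on $n$ and $\alpha_2/\alpha_1$. Lemma~\ref{lem:decay} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\ge2$. By Theorem~\ref{thm:contact}, each $x\in\mathcal R$ has exactly one $y$ with $(x,y)\in\Gamma$. We take this $y$ as $T(x)$, and then \eqref{eq:contact} is \eqref{eq:biholder}. If $x_0$ is interior to $X$, the set $\{x\in\Omega:D(x,T(x_0))=0\}$ is convex in the coordinates $p_{T(x_0)}$ and meets $X$ only at $x_0$. It is therefore $\{x_0\}$, which is strict $c$-convexity. In case (2) we take $\mathcal R=X$, and $T$ is onto because $\Gamma$ projects onto $Y$.

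If $n=1$, then $\Omega$, $\Ob$ and $Y$ are intervals. By \eqref{Twist}, $\Delta(x,x';y,y')$ has a fixed strict sign for $x<x'$ and $y<y'$. So $\Gamma$ is monotone and $T$ is the monotone rearrangement, which is bi-Lipschitz on each interval contained in $X$. The conclusions follow in the same way.
\end{proof}

\appendix
\section{A degenerate cost satisfying Loeper's principle}

We prove Proposition~\ref{prop:example}. For $|x|,|y|\le R$ put
\[
\tau(x)=\log\frac1{|x|},\qquad k(x)=|x|\,\tau(x)^{-1/4},\qquad\omega(s,t)=\Big(\frac1s+\frac1t\Big)^{\epsilon},
\]
and define the symmetric function
\[
b(x,y)=\omega(\tau(x),\tau(y))\,\big(\ip xy+k(x)k(y)\big),
\]
with $b=0$ if $x=0$ or $y=0$. Here $\epsilon\in(0,1)$ and $R$ are small, and $B=\{|x|<R\}$. Away from $x=0$ and $y=0$,
\[
\nabla_xb=\omega(\tau(x),\tau(y))\big(y+O(|y|\,\tau(x)^{-1/4})\big).
\]
This extends continuously, so $b\in C^1$, and $p_0(x)=\tau(x)^{-\epsilon}x$. In particular $\nabla_x\nabla_yb(0,0)=0$. For fixed $y\ne0$, the function $f_{0,y}(sy)$ is comparable to $s$ as $s\downarrow0$, whereas $|p_0(sy)|=o(s)$. Thus (QQConv) fails.

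\subsection*{A normal form}
Fix $x_0,y_0\ne0$, and put
\[
a=\tau(x_0),\quad\bar a=\tau(y_0),\quad S=a+\bar a,\quad E=(a\bar a)^{-1/4},\quad\nu=\epsilon S^{-2}.
\]
Near the spheres $|x|=|x_0|$ and $|y|=|y_0|$ use the coordinates
\[
\hat x=\frac{\omega(\tau(x),\bar a)}{\omega(a,\bar a)}\frac x{|x_0|},\qquad\hat y=\frac{\omega(a,\tau(y))}{\omega(a,\bar a)}\frac y{|y_0|}.
\]
They differ from $x/|x_0|$ and $y/|y_0|$ by $O(1/a)$ and $O(1/\bar a)$. Here and below, errors are measured in $C^4$ at unit scale, with constants independent of $\epsilon$ and $R$. Write $s=\tau(x)-a$ and $t=\tau(y)-\bar a$. Up to a positive constant factor,
\[
b=\Big(1-\frac{st}{(S+s)(S+t)}\Big)^{\epsilon}b_0,\qquad b_0=\ip{\hat x}{\hat y}+E\,K(\hat x)\bar K(\hat y),
\]
where $K(\hat x)=|\hat x|(a/\tau(x))^{1/4}$ and $\bar K$ is defined in the same way. Since $s=-\log|\hat x|+O(1/a)$, and similarly for $t$,
\begin{equation}\label{eq:normal}
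b=b_0-\nu\psi+O(\nu E'),\qquad\psi=\ip{\hat x\log|\hat x|}{\hat y\log|\hat y|},
\end{equation}
with $E'=E+1/\min\{a,\bar a\}$.

\subsection*{Twist and convexity}
By \eqref{eq:normal}, for small $R$ the mixed Hessian at nonzero $x,y$ is a positive multiple of a matrix close to the identity. Integrating along segments gives $\ip{q_x(y')-q_x(y)}{y'-y}>0$ for $x\ne0$ and $y\neq y'$. The map $q_0$ is visibly injective, so \eqref{Twist} holds.

Also by \eqref{eq:normal}, for $x\ne0$ and $r\le R$ a multiple of $y\mapsto q_x(ry)$ is $C^2$ close to the identity near the unit sphere. So $q_x$ maps the sphere of radius $r$ to the boundary of a convex body, and hence maps the ball onto that body. For $x=0$ this is clear, as $q_0$ is radial. This gives \eqref{DomConv} and the $c$-convexity of concentric balls.

\subsection*{The cross curvature}
For tangent vectors $\xi$ at $x_0$ and $\zeta$ at $y_0$, let
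\[
\mathcal C(\xi,\zeta)=b_{\xi\xi\zeta\zeta}-\ip{\nabla_yb_{\xi\xi}}{(\nabla_x\nabla_yb)^{-1}\nabla_xb_{\zeta\zeta}}.
\]
This expression is invariant under changes of coordinates in each variable \cite{KM}. We show that $\mathcal C\ge0$ whenever $b_{\xi\zeta}=0$.

Use the coordinates $\hat x,\hat y$. Let $\xi,\zeta$ be unit vectors, and let $\beta,\bar\beta\in[0,1]$ be the sines of their angles with $\hat x,\hat y$. At $|\hat x|=1$, the first and second radial derivatives of $K$ are $1+O(1/a)$ and $1/(4a)+O(1/a^2)$. Hence $K_{\xi\xi}\ge C^{-1}(\beta^2+1/a)$, and likewise for $\bar K$. The cross curvature of $b_0$ is $EK_{\xi\xi}\bar K_{\zeta\zeta}(1+O(E))$. The third derivatives of $b_0$ are $O(E)$, and $\nu\le E$. So \eqref{eq:normal} gives
\[
\mathcal C\ge C^{-1}\Pi-\nu|\psi_{\xi\xi\zeta\zeta}|-C\nu E',\qquad\Pi=E\Big(\beta^2+\frac1a\Big)\Big(\bar\beta^2+\frac1{\bar a}\Big).
\]
At $|\hat x|=1$,
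\[
\partial_\xi^2(\hat x\log|\hat x|)=2\ip\xi{\hat x}\xi+(1-2\ip\xi{\hat x}^2)\hat x=\pm\xi+O(\beta).
\]
The condition $b_{\xi\zeta}=0$ gives $|\ip\xi\zeta|\le CE$. Thus $|\psi_{\xi\xi\zeta\zeta}|\le C(\beta+\bar\beta+E)$, and
\[
\mathcal C\ge C^{-1}\Pi-C\epsilon S^{-2}\Big(\beta+\bar\beta+E+\frac1{\min\{a,\bar a\}}\Big).
\]
Since $E\ge S^{-1/2}$ and $\beta^2+1/a\ge\beta S^{-1/2}$, and similarly for $\bar\beta$, each of the four terms in parentheses is at most $S^2\Pi$. Therefore $\mathcal C\ge0$ if $\epsilon$ is small.

\subsection*{Loeper's principle}
We follow the argument of Kim and McCann \cite{KM}, avoiding the singular set. Let $x_0\ne x_1$ be nonzero, and put $G=g_{x_0,x_1}\circ q_{x_0}^{-1}$. Take $y\ne0$ and a vector $v$ orthogonal to $\nabla G$ at $q=q_{x_0}(y)$. Put
\[
y(t)=q_{x_0}^{-1}(q+tv),\qquad x(s)=p_y^{-1}\big((1-s)p_y(x_0)+sp_y(x_1)\big).
\]
Suppose first that $x(s)\neq0$ for all $s\in[0,1]$, and let $\phi(s)=\partial_t^2b(x(s),y(t))|_{t=0}$. Then $\phi'(0)=0$ and $\phi''=\mathcal C(\dot x,\dot y)$. Moreover $b_{\dot x\dot y}=\ip{\nabla G}v=0$. Hence
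\[
\nabla^2G(v,v)=\phi(1)-\phi(0)\ge0 .
\]
Because $n\ge2$ and $\nabla G\neq0$, the restriction on $x(s)$ is removed by perturbing $x_1$ and $v$.

It follows that along any compact segment avoiding $q_{x_0}(0)$ we have $G''\ge-C|G'|$, with $C$ depending on the segment. So $G'$ remains positive once it is positive, and $G$ is quasiconvex on that segment. The remaining segments, and the cases $x_0=0$ or $x_1=0$, follow by continuity. Since $b$ is symmetric, \eqref{gLp} holds for $c=-b$.\qed

\end{document}
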